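\documentclass[11pt,leqno]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1.1in]{geometry}
\newcommand{\R}{{\mathbb R}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\K}{{\mathcal K}}
\newcommand{\A}{{\mathcal A}}
\newcommand{\HS}{{\mathcal H}}
\newcommand{\Fl}{{\mathcal L}}
\newcommand{\eps}{\varepsilon}
\newcommand{\la}{\lambda}
\newcommand{\one}{{\mathbf 1}}
\newcommand{\jp}[1]{\langle #1\rangle}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{defi}[theorem]{Definition}
\numberwithin{equation}{section}

\begin{document}
\title{Dispersive estimates for Schr\"odinger equations with large time-dependent potentials in three dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
\noindent Let $U(t,s)$ be the propagator of $i\partial_t\psi=-\Delta\psi+V(t,x)\psi$ on $\R^3$. Rodnianski and Schlag proved that $\|U(t,s)\|_{L^1\to L^\infty}\le C|t-s|^{-3/2}$ if $V$ is small in a scaling-invariant norm. We remove the smallness. For time-periodic $V=\sum V_k(x)e^{-ik\omega t}$ of any size, with $\sum|V_k|$ in the closure of the bounded compactly supported functions in the global Kato norm, the estimate holds on the absolutely continuous subspace as soon as there is no threshold state. For a class of large rough potentials with arbitrary time dependence, we show that $\|U(t,s)\|_{L^1\to L^\infty}\le C(1+|t-s|^{-3/2})$ always holds. For this class the dispersive estimate is equivalent to a single Strichartz estimate $L^p_tL^r_x$ with $r>3$, and the number $3$ cannot be lowered. In particular the dispersive estimate holds for smooth, compactly supported, repulsive potentials, whatever their size and time dependence.
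\end{abstract}

\section{Introduction}

The free Schr\"odinger group on $\R^3$ maps $L^1$ to $L^\infty$ with norm $(4\pi|t|)^{-3/2}$. We ask when the propagator $U(t,s)$ of
\begin{equation}\label{eq:S}
i\partial_t\psi=-\Delta\psi+V(t,x)\psi,\qquad V\text{ real},
\end{equation}
satisfies, possibly after bound states have been removed,
\begin{equation}\label{eq:disp}
\|U(t,s)\|_{L^1\to L^\infty}\le C|t-s|^{-\frac32}.
\end{equation}

For time independent $V$ the question is well understood. Journ\'e, Soffer and Sogge \cite{JSS} proved the estimate on the continuous subspace when zero is neither an eigenvalue nor a resonance. Their hypotheses on $V$ were weakened by Yajima \cite{Y1} and by several later authors. Write
\[
\|f\|_\K=\sup_y\int_{\R^3}\frac{|f(x)|}{|x-y|}\,dx
\]
for the global Kato norm, and $\K_0$ for the closure in this norm of the space $L^\infty_c$ of bounded functions with compact support. Beceanu and Goldberg \cite{BG} reached the scaling-invariant class $\K_0$, assuming that there are no eigenvalues or resonances in $[0,\infty)$. A resonance at zero slows the decay to $t^{-1/2}$, see \cite{JK}. Integrable eigenfunctions at zero do no harm \cite{G2}.

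The basic result for time dependent $V$ is due to Rodnianski and Schlag \cite{RS}. Let $Y$ be the space of measurable functions $V(t,x)=\int e^{-it\tau}\mu_x(d\tau)$, where the $\mu_x$ are complex measures, such that
\[
\|V\|_Y:=\|V^\sharp\|_\K<\infty,\qquad V^\sharp(x):=\|\mu_x\|.
\]
They proved \eqref{eq:disp} when $\|V\|_Y<4\pi$ and $\sup_t\|V(t)\|_{3/2}$ is small. For large potentials the known results are of other kinds. In the time-periodic case, Galtbayar, Jensen and Yajima \cite{GJY} obtained decay in weighted $L^2$ spaces, and Goldberg \cite{G1} obtained Strichartz estimates. Soffer and Wu proved $L^p$ bounds at high frequency for certain potentials that are regular in $x$ \cite{SW1}, and local decay and Strichartz estimates for quasi-periodic potentials in dimensions $n\ge5$ \cite{SW2}. Moving potentials are treated in \cite{RSS,Be}. We know of no earlier proof of the $L^1\to L^\infty$ estimate for a general class of large time-periodic potentials, even smooth ones with compact support.

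We work with the following class.

\begin{defi}\label{def:adm}
A potential is \emph{admissible} if $V=Z+W$, where $Z,W$ are real, $\|Z\|_Y<4\pi$, and
\[
|W(t,x)|\le w(x),\qquad |W(t,x)-W(s,x)|\le w(x)|t-s|^\alpha
\]
for some $\alpha\in(\frac12,1]$ and $w\in L^1\cap L^\infty(\R^3)$. We always take $w$ bounded below by a positive constant on each compact set, and we put $\rho=w^{1/2}$.
\end{defi}

Every real $V\in Y$ with $V^\sharp\in\K_0$ is admissible, whatever its size (Lemma~\ref{lem:approx}). The part $W$ need not be small or continuous in $x$, and its Fourier transform in $t$ need not be a measure. Admissible potentials have unitary propagators, see Section~\ref{sec:prop}.

To allow for bound states, let $\phi_1,\dots,\phi_J$, $J\ge0$, be solutions of \eqref{eq:S} that are orthonormal in $L^2(\R^3)$ and satisfy $|\phi_j(t,x)|\le w(x)$. Let $\Pi(t)$ be the orthogonal projection onto the span of the $\phi_j(t)$, and set
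\[
U^c(t,s)=U(t,s)(1-\Pi(s)).
\]
Thus $U^c=U$ if $J=0$. Let $N(T)$ be the supremum, over intervals $I$ of length $T$, of the norm on $L^2(I\times\R^3)$ of the operator $f\mapsto\int_{s\in I,\,s<t}\rho\,U^c(t,s)\rho f(s)\,ds$. Unitarity gives $N(T)\le CT$.

\begin{theorem}\label{thm:main}
Let $V$ be admissible. Then
\begin{equation}\label{eq:always}
\|U(t,s)\|_{L^1\to L^\infty}\le C\big(1+|t-s|^{-\frac32}\big)\quad\text{for all }t\ne s.
\end{equation}
Moreover, the following statements are equivalent.
\begin{enumerate}
\item[(i)] $\|U^c(t,s)\|_{L^1\to L^\infty}\le C|t-s|^{-\frac32}$ for all $t\neq s$.
\item[(ii)] $\|U^c(t,0)f\|_{L^p_tL^r_x(\R\times\R^3)}\le C\|f\|_2$ for one pair $(p,r)$ with $\frac2p+\frac3r=\frac32$ and $3<r\le6$.
\item[(iii)] $\liminf_{T\to\infty}T^{-\frac12}N(T)=0$.
\end{enumerate}
\end{theorem}

In particular, local decay of $\rho U^c(t,s)\rho$ at any uniform rate $o(|t-s|^{-1/2})$ implies (i). The exponents cannot be improved. For a rapidly decaying time independent potential with a resonance at zero, the local decay rate is $t^{-1/2}$ by \cite{JK}, so (i) fails. Yet the Strichartz estimates hold for all $r<3$, by the $L^{r'}\to L^r$ bounds of \cite{Y2}.

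For periodic potentials we verify (iii) under a hypothesis at the threshold alone. Let $V=\sum_{k\in\Z}V_k(x)e^{-ik\omega t}$, so that $V^\sharp=\sum|V_k|$. A \emph{state of quasi-energy} $\la\in\R$ is a function $u=\sum_n u_n(x)e^{-i(\la+n\omega)t}$ such that
\begin{equation}\label{eq:state}
\sum_n\int V^\sharp|u_n|^2\,dx<\infty,\qquad u_n=-(-\Delta-\la-n\omega-i0)^{-1}\sum_kV_ku_{n-k}.
\end{equation}
We write $u^\sharp=\sum|u_n|$. Let $P_{ac}(s)$ be the projection onto the absolutely continuous subspace of the monodromy operator $U(s+2\pi/\omega,s)$.

\begin{theorem}\label{thm:per}
Let $V$ be real and time-periodic, with $V^\sharp\in\K_0$. Suppose that zero is the only state of quasi-energy $0$ or, more generally, that every such state has $u^\sharp\in L^1$. Then $1-P_{ac}(s)$ has finite rank, and
\[
\|U(t,s)P_{ac}(s)\|_{L^1\to L^\infty}\le C|t-s|^{-\frac32}\quad\text{for all }t\ne s.
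\]
For any real periodic $V$ with $V^\sharp\in\K_0$, the potential $gV$ satisfies the hypothesis for all real $g$ outside a discrete set.
\end{theorem}

Nothing is assumed about embedded eigenvalues or resonances away from the threshold. For time independent $V$ and large $\omega$, the theorem contains that of \cite{BG}. The next result covers arbitrary, for instance quasi-periodic, time dependence.

\begin{cor}\label{cor:appl}
Let $V$ be admissible. Then \eqref{eq:disp} holds in each of the following cases.
\begin{enumerate}
\item[(a)] $\|\sup_t|V(t,\cdot)|\,\|_\K<4\pi$, or $\sup_t\|V(t)\|_{3/2}<c_0$ with a small absolute constant $c_0$.
\item[(b)] $V$ is smooth with bounded derivatives of all orders, vanishes for $|x|\ge R$, and satisfies $x\cdot\nabla_xV\le0$.
\item[(c)] $Z=0$, and for no weak-$*$ limit $V'$ of time translates of $V$ is there a function $u\neq0$ with
\begin{equation}\label{eq:trapped}
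\sup_{t\in\R}\|\rho u(t)\|_2<\infty,\qquad u(t)=-i\int_{-\infty}^te^{i(t-s)\Delta}V'(s)u(s)\,ds.
\end{equation}
\end{enumerate}
If $Z=0$, the condition in (c) is also necessary for \eqref{eq:disp}.
\end{cor}

By (a), the $L^{3/2}$ condition in the theorem of \cite{RS} can be dropped. Alternatively one can keep it and replace the smallness of $\|V\|_Y$ by $V^\sharp\in\K_0$. We do not decide the borderline case $r=3$ of (ii), and we do not claim that the restriction $\alpha>\frac12$ is optimal.

The proof starts, as in \cite{RS}, from the oscillatory integrals in the Born series. We bound them by a constant that is independent of the order of the term, which allows us to place all terms in one Banach algebra of operators in the time variable. As in \cite{BG}, high energies are then summed by a Neumann series. The required smallness comes here from the smoothing effect of circular means. Low energies are treated in the time domain, by a localization argument of the kind used for Wiener's lemma by Jaffard \cite{Ja} and Sj\"ostrand \cite{Sj}. In the periodic case we use the Floquet--Fredholm framework of \cite{GJY,G1} and a version of Agmon's bootstrap \cite{Ag} adapted to the Kato norm. Bound states are removed by adding an absorbing term; modifications of this type appear in \cite{Be}.

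Section~\ref{sec:prop} constructs the propagator and Section~\ref{sec:osc} estimates the oscillatory integrals. Section~\ref{sec:high} deals with high energies. Theorem~\ref{thm:main}, Theorem~\ref{thm:per} and Corollary~\ref{cor:appl} are proved in Sections~\ref{sec:together}, \ref{sec:per} and~\ref{sec:appl}, respectively.

\section{Rough potentials and their propagators}\label{sec:prop}

Let $H_0=-\Delta$. For $\Im\la\ge0$, let $R_0(\la)$ be the operator with kernel $e^{i\sqrt\la|x-y|}/(4\pi|x-y|)$, where $\sqrt\la$ lies in the closed first quadrant. We note that $L^1\cap L^\infty\subset\K_0$.

\begin{lemma}\label{lem:approx}
If $0\le v\in\K_0$ and $E_n=\{|x|\le n,\ v\le n\}$, then $\|v\one_{E_n^c}\|_\K\to0$. If $V\in Y$ is real and $V^\sharp\in\K_0$, then $V$ is admissible. One can arrange that $\|Z\|_Y$ is as small as desired, that $Z^\sharp+W^\sharp=V^\sharp$, that $W^\sharp\in L^\infty_c$, and that the time frequencies of $W$ are bounded.
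\end{lemma}

\begin{proof}
If $f\in L^\infty_c$ and $n$ is large, then $v\le2|v-f|$ on $E_n^c$. This gives the first claim. Now take $v=V^\sharp$ and let $W=\one_{E_n}(x)\int_{|\tau|\le L}e^{-it\tau}\mu_x(d\tau)$. As $L\to\infty$, the function $\one_{E_n}|\mu_x|(\{|\tau|>L\})$ tends to zero in $L^2(E_n)$, hence in $\K$. So $Z=V-W$ is small in $Y$ if first $n$ and then $L$ are taken large. Definition~\ref{def:adm} holds with $\alpha=1$ and $w=(1+L)W^\sharp+e^{-|x|}$.
\end{proof}

We shall use an inequality from \cite[Section 2]{RS}. Let $z\ge0$, $\theta=\|z\|_\K/4\pi$, and $\ell=\sum_{j=0}^k|x_j-x_{j+1}|$. Then
\begin{equation}\label{eq:chain}
\int_{\R^{3k}}\frac{z(x_1)\cdots z(x_k)}{\prod_{j=0}^k4\pi|x_j-x_{j+1}|}\;\ell\;dx_1\cdots dx_k\le\frac{k+1}{4\pi}\,\theta^k .
\end{equation}
Indeed, each summand of $\ell$ cuts the chain into two pieces, which can be integrated starting from the cut. Since $\ell\ge|x_0-x_{k+1}|$, the integral without the factor $\ell$ is at most $|x_0-x_{k+1}|^{-1}$ times the right-hand side.

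A \emph{weight} is a function $\sigma\ge0$ with $\|\sigma^2\|_\K<\infty$. For two weights, the Cauchy--Schwarz inequality gives
\begin{equation}\label{eq:schur}
\|\sigma_1R_0(\la)\sigma_2\|_{L^2\to L^2}\le(4\pi)^{-1}\|\sigma_1^2\|_\K^{1/2}\|\sigma_2^2\|_\K^{1/2}.
\end{equation}
Put $D=i\partial_t$ and
\[
GF(t)=i\int_{-\infty}^te^{-i(t-s)H_0}F(s)\,ds,\qquad\text{so that }G=R_0(D).
\]
By Plancherel's theorem, $\sigma_1G\sigma_2$ obeys the bound \eqref{eq:schur} on $L^2_{t,x}$. By Kato's theory of smooth operators \cite{Ka}, $f\mapsto\sigma e^{-itH_0}f$ is bounded from $L^2$ to $L^2_{t,x}$, and $G\sigma$ is bounded from $L^2_{t,x}$ to $C_b(\R;L^2)$.

A \emph{solution} of \eqref{eq:S} is a function $\psi\in C(\R;L^2)$ that satisfies Duhamel's formula and has $\sigma\psi\in L^2_{loc}(\R;L^2)$ for every weight $\sigma$. Suppose first that $V=Z$. Duhamel's formula is then an equation for $(Z^\sharp)^{1/2}\psi$ in $L^2_{t,x}$, and the operator in it has norm at most $\|Z\|_Y/4\pi<1$. The Neumann series gives a unique solution $U_Z(t,s)f$, with $\|\sigma U_Z(\cdot,s)f\|_{L^2_{t,x}}\le C_\sigma\|f\|_2$. A uniformly bounded, strongly continuous family of operators $Q(t)$ on $L^2$, such as $W(t)$, can then be added by the Dyson series. The resulting solutions satisfy
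\begin{equation}\label{eq:loc}
\|\sigma\psi\|_{L^2(I\times\R^3)}\le C_\sigma\sup_{t\in I}\|\psi(t)\|_2\qquad(|I|=1).
\end{equation}
The propagators of the bounded real potentials $V\one_{\{Z^\sharp\le n\}}$ are unitary. They converge strongly to $U(t,s)$, as one sees term by term in these series. Hence $U(t,s)$ is unitary.

We define $G_Z$, $G_V$ and $G^c$ like $G$, with $U_Z$, $U$ and $U^c$ in place of the free propagator. Then
\begin{equation}\label{eq:res}
G_Z=\sum_{k\ge0}(-1)^kG(ZG)^k,\qquad G_V=G_Z-G_ZWG_V=G_Z-G_VWG_Z .
\end{equation}

\section{A uniform estimate for oscillatory integrals}\label{sec:osc}

The integrals below are those that arise in \cite{RS}, where they are bounded with a polynomial loss in $m$. We need a bound without this loss.

\begin{lemma}\label{lem:osc}
Let $\Phi(\la)=\sum_{j=1}^mr_j\sqrt{\la+\tau_j}$, where $r_j\ge0$ and $\tau_j\in\R$, and let $\ell=\sum r_j$. The distribution $h(t)=\frac1{2\pi}\int_\R e^{-it\la+i\Phi(\la)}\,d\la$ vanishes for $t<0$ and is continuous for $t>0$. There is an absolute constant $C_0$ such that
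\[
|h(t)|\le C_0\,\ell\,t^{-\frac32}\qquad(t>0).
\]
\end{lemma}

\begin{proof}
The function $e^{i\Phi}$ is analytic and bounded by $1$ in the upper half-plane. So $h$ is supported in $t\ge0$, and $e^{-t}h(t)$ is the transform of $e^{i\Phi(\cdot+i)}$. On the line $\Im\la=1$ we have $|\Phi^{(k)}|\lesssim\sum r_j|\la+\tau_j|^{\frac12-k}$. On this line, therefore,
\[
\|\Phi'\|_3+\|\Phi'\|_\infty+\|\Phi''\|_1+\|\Phi'''\|_1\lesssim\ell,\qquad\text{and so}\qquad\|\partial_\la^3e^{i\Phi}\|_1\lesssim\ell+\ell^3 .
\]
Hence $h$ is continuous for $t>0$, and $|h(1)|\lesssim\ell+\ell^3$. The substitution $\la\mapsto\la/t$ reduces the lemma to $t=1$. It remains to show that $|h(1)|\lesssim\ell$ when $\ell\ge1$. For this it suffices to bound $\int e^{-i\la+i\Phi(\la)}\psi(\eps\la)\,d\la$ uniformly in $\eps$, where $\psi\in C_0^\infty$ and $\psi(0)=1$.

On the real axis, $\Im\Phi=\sum r_j(\la+\tau_j)_-^{1/2}$ decreases from $\infty$ to $0$. Define $\la_n$ by $\Im\Phi(\la_n)=n$ for $n\ge1$, and put $\la_0=\infty$. Fix $n\ge1$ and set
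\[
d_j=(\la_n+\tau_j)_-,\qquad\Psi(\la)=\sum r_j\sqrt{\la+\tau_j+d_j}.
\]
Then $\Psi$ is real on $I_n=(\la_n,\la_{n-1})$. The function $\sqrt{u-d}-\sqrt u$ has total variation at most $3\sqrt d$ on $u\ge0$. Hence $\Phi-\Psi$ has variation at most $3\sum r_j\sqrt{d_j}=3n$ on $I_n$. Since $\Im\Phi\ge n-1$ there, the amplitude $e^{i(\Phi-\Psi)}\psi(\eps\la)$ has supremum and variation $O(ne^{-n})$ on $I_n$.

The derivative of the phase $\la-\Psi(\la)$ is increasing. With $a_j=(\la+\tau_j+d_j)^{-1/2}$, H\"older's inequality gives
\[
-\Psi''=\tfrac14\sum r_ja_j^3\ge\tfrac14\,\ell^{-2}\Big(\sum r_ja_j\Big)^3=2\ell^{-2}(\Psi')^3.
\]
So on the interval where $|1-\Psi'|\le\frac12$, the second derivative of the phase is at least $\ell^{-2}/4$. Apply van der Corput's second derivative test on this interval and the first derivative test on its complement. This shows that the integral of $e^{-i(\la-\Psi)}$ over any bounded subinterval of $I_n$ is $O(\ell)$. Thus $I_n$ contributes $O(\ell ne^{-n})$, and we sum over $n$.
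\end{proof}

\section{Small potentials and high energies}\label{sec:high}

\subsection{An algebra of operators in the time variable}

A \emph{word of length $\ell$} is an operator on $L^2(\R_t)$ of the form $S=e^{-i\tau_0t}e^{i\Phi(D)}$, with $\Phi$ and $\ell$ as in Lemma~\ref{lem:osc}. Words are contractions. They are also causal, meaning that they preserve the functions supported in $[s,\infty)$, for every $s$. Since $f(D)e^{-i\tau t}=e^{-i\tau t}f(D+\tau)$, a product of words is a word, and the lengths add.

Let $\mathcal C$ be the closure, in the weak operator topology, of the absolutely convex hull of all operators $S/(1+\ell)$. Let $\A$ be the Banach space with unit ball $\mathcal C$. Multiplication is separately weakly continuous, so $\A$ is a Banach algebra of causal operators. Its norm is weakly lower semicontinuous. By the Hahn--Banach theorem, $\|\int T\|_\A\le\int\|T\|_\A$ for weak integrals. In particular, multiplication by $\int e^{-it\tau}\mu(d\tau)$ has norm at most $\|\mu\|$ in $\A$.

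Lemma~\ref{lem:osc} shows that for $T\in\A$, and for $a,b$ whose supports are a positive distance apart,
\begin{equation}\label{eq:offdiag}
|\jp{Ta,b}|\le C_0\|T\|_\A\iint|t-s|^{-\frac32}|a(s)||b(t)|\,ds\,dt.
\end{equation}

We need a cutoff to low energies that belongs to $\A$. For $\kappa\ge3$ let
\[
\chi=\big(1-i\sqrt D/\kappa\big)^{-3}=\int_0^\infty e^{ih\sqrt D}\,\nu_\kappa(dh),\qquad\nu_\kappa(dh)=\tfrac12\kappa^3h^2e^{-\kappa h}\,dh .
\]
Here $\nu_\kappa$ is a probability measure with mean $3/\kappa$, so $\|\chi\|_\A\le2$. The symbol of $\chi$ is integrable. Hence $\chi S$ and $S\chi$ map $L^1$ to $L^\infty$, uniformly over all words $S$. Combining this with \eqref{eq:offdiag}, we find that for $T\in\A$ the operators $\chi T$ and $T\chi$ have kernels bounded by
\begin{equation}\label{eq:chi}
C_\kappa\|T\|_\A\jp{t-s}^{-\frac32}.
\end{equation}

\subsection{The small part of the potential}

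We regard operators on functions of $(t,x)$ as integral operators in $x$ whose kernels take values in $\A$. For instance, $G(x,y)=e^{i|x-y|\sqrt D}/(4\pi|x-y|)$. We call such an operator $\Gamma$ \emph{dispersive} if
\[
|\jp{\Gamma F,F'}|\le C\iint|t-s|^{-\frac32}\|F(s)\|_1\|F'(t)\|_1\,ds\,dt
\]
whenever $F,F'\in\rho L^2_{t,x}$ have time supports a positive distance apart. By \eqref{eq:offdiag}, $\Gamma$ is dispersive if $\sup_{x,y}\|\Gamma(x,y)\|_\A<\infty$.

\begin{prop}\label{prop:small}
If $\|Z\|_Y<4\pi$, then $G_Z$ is dispersive, $U_Z$ satisfies \eqref{eq:disp}, and
\begin{equation}\label{eq:GZ}
\|G_Z(x,y)\|_\A\le C(1+|x-y|^{-1}).
\end{equation}
\end{prop}

\begin{proof}
Fix the intermediate points $x_1,\dots,x_k$ in the kernel of $G(ZG)^k$. The integrand is then a superposition of words of length $\ell=\sum|x_j-x_{j+1}|$, with total mass at most $\prod Z^\sharp(x_j)/\prod4\pi|x_j-x_{j+1}|$. Apply \eqref{eq:chain} and sum over $k$. This gives \eqref{eq:GZ}. Together with Lemma~\ref{lem:osc}, it also shows that $G_Z$ is dispersive. To obtain \eqref{eq:disp}, let $F$ and $F'$ concentrate at two times and use the strong continuity of $U_Z$.
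\end{proof}

\subsection{The large part at high energies}

Let $\HS$ be the space of $\A$-valued kernels with finite norm
\[
\|\Gamma\|_\HS^2=\iint\|\Gamma(x,y)\|_\A^2\,w(x)w(y)\,dx\,dy.
\]
These kernels define bounded operators from $\rho L^2_{t,x}$ to $\rho^{-1}L^2_{t,x}$. Since $w\in L^1\cap L^\infty$,
\begin{equation}\label{eq:wint}
\sup_x\int(1+|x-z|^{-1})^2w(z)\,dz<\infty .
\end{equation}
In particular $G,G_Z\in\HS$.

Fix $\beta\in(\frac12,\alpha)$ and $M>0$. Let $\mathcal W$ be the set of potentials $W'$ with $\|W'(\cdot,x)\|_{H^\beta(\R)}\le Mw(x)$. Writing $W'=\int e^{-it\tau}W_\tau(x)\,d\tau$ and using the Cauchy--Schwarz inequality, we have
\begin{equation}\label{eq:Wtau}
\int|W_\tau(x)|\,d\tau\le Cw(x),\qquad\int\|W_\tau\|_2\,d\tau\le C .
\end{equation}
Put $A=W'(1-\chi)$. Then $\|A(x)\|_\A\le Cw(x)$, and therefore
\begin{equation}\label{eq:comp}
\|\Gamma_1A\Gamma_2\|_\HS\le C_1\|\Gamma_1\|_\HS\|\Gamma_2\|_\HS ,
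\end{equation}
with $C_1$ independent of $\kappa$ and of $W'\in\mathcal W$.

\begin{lemma}\label{lem:high}
As $\kappa\to\infty$, $\|G_ZAG_Z\|_\HS\to0$ uniformly in $W'\in\mathcal W$.
\end{lemma}

\begin{proof}
We first reduce to the case $Z=0$. Let $Z_n=Z\one_{\{|x|\le n,\,Z^\sharp\le n\}}$ and $\Gamma_n=\sum_{k\le n}(-1)^kG(Z_nG)^k$. By \eqref{eq:chain} and dominated convergence, $\Gamma_n(x,y)\to G_Z(x,y)$ in $\A$ for $x\ne y$. The $\Gamma_n$ satisfy \eqref{eq:GZ} uniformly, so $\Gamma_n\to G_Z$ in $\HS$. Let $A_n=\one_{\{|x|\le n\}}A$. Then $G_Z(A-A_n)G_Z\to0$ in $\HS$, uniformly in $\kappa$ and $W'$. By \eqref{eq:comp}, it is thus enough to treat $\Gamma_nA_n\Gamma_n$ for fixed $n$.

Each term of $\Gamma_nA_n\Gamma_n$ is $GA_nG$, multiplied by powers of $GZ_n$ on the left and of $Z_nG$ on the right. Since $Z_n^\sharp\le C_nw$, we get $\|\Gamma_nA_n\Gamma_n\|_\HS\le C_n\|GA_nG\|_\HS$. Moreover $\|GA_nG(x,y)\|_\A\le C$ by \eqref{eq:wint}, and $w\in L^1$. In view of \eqref{eq:Wtau}, it therefore suffices to prove the following. If $B$ is a ball and $f\in L^2$ is supported in $B$, then
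\begin{equation}\label{eq:goal}
\int_B\big\|[Gfe^{-i\tau t}(1-\chi)G](x,y)\big\|_\A\,dy\le\eps_B(\kappa)\|f\|_2\qquad(x\in B,\ \tau\in\R),
\end{equation}
where $\eps_B(\kappa)\to0$ as $\kappa\to\infty$.

Let $R$ be the diameter of $B$, and write $y=x+be$ with $e\in S^2$. Let $m(r,r')$ be the mean of $f$ over the circle $\{z:|z-x|=r,\ |z-y|=r'\}$, and let $m=0$ if there is no such circle. In the coordinates $r$, $r'$ and the angle $\varphi$ about the axis through $x$ and $y$, we have $dz=b^{-1}rr'\,dr\,dr'\,d\varphi$. So the kernel in \eqref{eq:goal} equals
\[
\frac1{8\pi b}\iiint\big[m(r,r')-m(r,r'-h)\big]\,e^{ir\sqrt D}e^{-i\tau t}e^{ir'\sqrt D}\,dr'\,dr\,\nu_\kappa(dh).
\]
Its norm in $\A$ is at most
\begin{equation}\label{eq:mdiff}
\frac{C_B}{b}\iiint|m(r,r')-m(r,r'-h)|\,dr'\,dr\,(1+h)\,\nu_\kappa(dh).
\end{equation}

Expand $f(x+r\,\cdot)=\sum_lf_l(r,\cdot)$ in spherical harmonics. The Funk--Hecke formula gives
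\[
m(r,r')=\sum_lp_l(r')f_l(r,e),\qquad p_l(r')=P_l\Big(\frac{r^2+b^2-r'^2}{2rb}\Big)\one_{\{|r-b|\le r'\le r+b\}},
\]
where $P_l$ is the Legendre polynomial. We have $|P_l|\le1$ on $[-1,1]$, and $P_l\to0$ pointwise on $(-1,1)$. Hence $p_l\to0$ in $L^2(\R)$ for fixed $r,b>0$, and the set $\{p_l\}$ is precompact in $L^2(\R)$. It follows that
\[
\delta(r,b,h):=\sup_l\|p_l-p_l(\cdot-h)\|_2\to0\quad(h\to0),\qquad\text{while}\quad\delta(r,b,h)^2\le8r .
\]
The difference in \eqref{eq:mdiff} is supported in a set of $r'$ of measure at most $4r$. By the Cauchy--Schwarz inequality and the orthogonality of the $f_l$,
\[
\int_{S^2}\int|m(r,r')-m(r,r'-h)|\,dr'\,de\le Cr^{1/2}\delta(r,b,h)\,\|f(x+r\,\cdot)\|_{L^2(S^2)}.
\]
Integrating in $r$ and $b$, we obtain \eqref{eq:goal} with
\[
\eps_B(\kappa)=C_B\int\Omega(h)(1+h)\,\nu_\kappa(dh),\qquad\Omega(h)=\int_0^R\Big(\int_0^R\frac{\delta(r,b,h)^2}{r}\,dr\Big)^{\frac12}db .
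\]
The function $\Omega$ is bounded, and $\Omega(h)\to0$ as $h\to0$ by dominated convergence. Hence $\eps_B(\kappa)\to0$.
\end{proof}

From now on, $\kappa$ is fixed so that $C_1\|G_ZAG_Z\|_\HS\le\frac12$ for all $W'\in\mathcal W$.

\begin{cor}\label{cor:G1}
The series $G_1=\sum_{k\ge0}(-1)^kG_Z(AG_Z)^k$ converges in $\HS$. The operator $G_1$ is dispersive and satisfies \eqref{eq:GZ}, with constants that are uniform in $W'\in\mathcal W$.
\end{cor}

\begin{proof}
Group the factors $G_Z$ in pairs. Then \eqref{eq:comp} gives convergence, with a uniform bound for $\|G_1\|_\HS$. Next,
\[
G_1-G_Z=-G_ZAG_Z+G_ZAG_1AG_Z .
\]
By \eqref{eq:GZ}, \eqref{eq:wint} and the Cauchy--Schwarz inequality, the kernel of the right-hand side is bounded in $\A$, uniformly in $x$ and $y$. Now apply Proposition~\ref{prop:small}.
\end{proof}

\section{From local decay to the dispersive estimate}\label{sec:together}

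\begin{prop}\label{prop:transfer}
Let $V$ be admissible and $0\le\gamma\le\frac32$. If $\|\rho U^c(t,s)\rho\|_{L^2\to L^2}\le C\jp{t-s}^{-\gamma}$ for $t\ge s$, then
\[
\|U^c(t,s)\|_{L^1\to L^\infty}\le C\big(|t-s|^{-\frac32}+\jp{t-s}^{-\gamma}\big)\qquad(t\ne s).
\]
\end{prop}

\begin{proof}
Since $U^c(t,s)^*=U^c(s,t)$, it suffices to consider times $t_0>s_0$. Take $\eta_0\in C_0^\infty(\R;[0,1])$ equal to $1$ on $[-1,1]$, and split $W=W'+W''$, where
\[
W''=(1-\eta_0(t-s_0))(1-\eta_0(t-t_0))W .
\]
By the H\"older condition on $W$, we have $W'\in\mathcal W$ with $M$ independent of $s_0$ and $t_0$. Let $A$ and $G_1$ be as in Section~\ref{sec:high}, and put
\[
\Lambda=W-A=W'\chi+W''.
\]
All our operators are causal, so we may compress them to the time interval $[s_0-1,t_0+1]$. On this interval they are bounded between the spaces $\rho^{\pm1}L^2_{t,x}$. From \eqref{eq:res} and $G_1=G_Z-G_ZAG_1=G_Z-G_1AG_Z$ we obtain
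\begin{equation}\label{eq:GV}
G_V=G_1-G_1\Lambda G_V=G_1-G_V\Lambda G_1 .
\end{equation}
We have $G^c=G_V(1-\Pi)=(1-\Pi)G_V$. Hence $G^c=G_1(1-\Pi)-G_1\Lambda G^c$ and $G^c=(1-\Pi)G_1-G^c\Lambda G_1$. Inserting the second identity into the first gives
\begin{equation}\label{eq:five}
G^c=G_1-G_1\Pi-G_1\Lambda G_1+G_1\Lambda\Pi G_1+G_1\Lambda G^c\Lambda G_1 .
\end{equation}

We test \eqref{eq:five} on $F=a(s)f(x)$ and $F'=b(t)g(x)$. Here $f,g\in L^\infty_c$ have $L^1$ norm $1$. The functions $a,b\ge0$ are bounded, have integral $1$, and are supported within distance $\frac14\min(1,t_0-s_0)$ of $s_0$ and $t_0$, respectively. Put
\[
h=\rho^{-1}\Lambda G_1F,\qquad h'=\rho^{-1}(G_1\Lambda)^*F'.
\]
We claim that
\begin{equation}\label{eq:h}
\|h(t)\|_2\le C\jp{t-s_0}^{-\frac32},\qquad\|h'(t)\|_2\le C\jp{t-t_0}^{-\frac32}.
\end{equation}
For the part $W''$ of $\Lambda$ this holds because $G_1$ is dispersive and $W''$ vanishes within distance $1$ of $s_0$ and $t_0$. For the part $W'\chi$, Corollary~\ref{cor:G1} and \eqref{eq:chi} give
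\[
|W'\chi G_1F(t,z)|\le Cw(z)\jp{t-s_0}^{-\frac32}\int(1+|z-y|^{-1})|f(y)|\,dy,
\]
and we use \eqref{eq:wint}. The bound for $h'$ follows in the same way, by applying \eqref{eq:chi} to $G_1(x,z)W'(z)\chi$.

We now estimate the five terms in \eqref{eq:five}. We shall use repeatedly that the convolution of $\jp t^{-3/2}$ with $\jp t^{-\gamma}$ is $O(\jp t^{-\gamma})$.

The first two terms are $O(|t_0-s_0|^{-3/2})$, because $G_1$ is dispersive and $\|\Pi(s)f\|_1\le C$.

In the third term, the kernel of $G_1W'\chi G_1$ is uniformly bounded in $\A$ by \eqref{eq:wint}, so this operator is dispersive. The contribution of $G_1W''G_1$ is at most $C\|w\|_1\int\jp{t_0-t}^{-3/2}\jp{t-s_0}^{-3/2}dt$.

The fourth term equals $\int\jp{\rho\,\Pi G_1F(t),h'(t)}\,dt$. It is $O(\jp{t_0-s_0}^{-3/2})$ once we show that
\[
|\jp{G_1F(t),\phi_j(t)}|\le C\jp{t-s_0}^{-\frac32}.
\]
For $|t-s_0|\ge1$ this holds because $G_1$ is dispersive. For the remaining $t$, note that $G_1F=G_V(F+\rho h)$ by \eqref{eq:GV}. Since $\phi_j$ is a solution,
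\[
\jp{G_1F(t),\phi_j(t)}=i\int_{s<t}\jp{F(s)+\rho h(s),\phi_j(s)}\,ds,
\]
which is bounded by \eqref{eq:h}.

The fifth term equals $\int\jp{\rho G^c\rho h(t),h'(t)}\,dt$. It is $O(\jp{t_0-s_0}^{-\gamma})$ by \eqref{eq:h} and the hypothesis.

Finally, let $a$ and $b$ concentrate at $s_0$ and $t_0$. Then $\jp{G^cF,F'}\to i\jp{U^c(t_0,s_0)f,g}$, and the proposition follows.
\end{proof}

The next lemma produces local decay from a bound on time intervals of one fixed length. For a kernel $K(t,s)$ we write $Ku(t)=\int K(t,s)u(s)\,ds$.

\begin{lemma}\label{lem:volterra}
There is an absolute constant $c>0$ with the following property. Let $K(t,s)$ be a strongly measurable family of operators on a Hilbert space, with $K(t,s)=0$ for $t<s$ and $\|K(t,s)\|\le A_0\jp{t-s}^{-3/2}$. Suppose that for some $p\in[1,\infty]$ and $T\ge1$,
\[
\|(1+K)^{-1}\|_{L^p(I)\to L^p(I)}\le M_0:=cA_0^{-1}\sqrt T\quad\text{whenever }|I|=T.
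\]
If $u$ is locally bounded, $(1+K)u=f$ on $[s,\infty)$, and $\|f(t)\|\le\jp{t-s}^{-3/2}$, then $\|u(t)\|\le C(A_0,T)\jp{t-s}^{-3/2}$.
\end{lemma}

\begin{proof}
Take $s=0$. We work on a finite interval $[0,t_1]$ and obtain bounds independent of $t_1$. The functions $\theta_j(t)=(1-|2t/T-j|)_+$ form a partition of unity, and $\theta_j$ is supported in an interval $I_j$ of length $T$. The kernel of the commutator $[K,\theta_j]$ is bounded by
\[
A_0\jp{t-t'}^{-\frac32}\min(1,2|t-t'|/T),
\]
and the integral of this function in either variable is $O(A_0T^{-1/2})$. If $|j-k|\ge3$, the kernel is $O(A_0(T|j-k|)^{-3/2})$ on $I_j\times I_k$. Thus, for all $j$ and $k$,
\[
\|[K,\theta_j]\|_{L^p(I_k)\to L^p(I_j)}\le CA_0T^{-\frac12}\jp{j-k}^{-\frac32}.
\]
Let $a_j=\|\theta_ju\|_{L^p([0,t_1])}$. Since $(1+K)\theta_ju=\theta_jf+\sum_k[K,\theta_j]\theta_ku$ on $I_j$, we get
\[
a_j\le C_TM_0\jp j^{-\frac32}+Cc\sum_k\jp{j-k}^{-\frac32}a_k .
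\]
So the finite number $a^*=\max_j\jp j^{3/2}a_j$ satisfies $a^*\le C_TM_0+C'c\,a^*$. For small $c$ this gives $a^*\le2C_TM_0$. The pointwise bound now follows from $u=f-\sum_jK\theta_ju$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
The bound \eqref{eq:always} is Proposition~\ref{prop:transfer} with $J=0$ and $\gamma=0$.

(i)$\Rightarrow$(ii). Since $U^c(t,0)U^c(s,0)^*=U^c(t,s)$, this is the abstract Strichartz theorem of Keel and Tao \cite{KT}.

(ii)$\Rightarrow$(iii). By interpolation with the $L^\infty_tL^2_x$ bound, we may assume that $2<p<4$. Multiplication by $\rho$ maps $L^r$ to $L^2$. So the kernel $\rho U^c(t,s)\rho$ defines a bounded operator from $L^{p'}_tL^2_x$ to $L^p_tL^2_x$. As $p'<p$, the Christ--Kiselev lemma \cite{CK} shows that its restriction to $s<t$ is bounded as well. H\"older's inequality then gives $N(T)\le CT^{1-2/p}=o(\sqrt T)$.

(iii)$\Rightarrow$(i). Put $Q(t)=W(t)-i\Pi(t)$. Because $|\phi_j|\le w$, we can write $Q=\rho q\rho$ with $q(t)$ uniformly bounded on $L^2$. The propagator of $H_0+Z+Q$ is
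\begin{equation}\label{eq:UQ}
U_Q(t,s)=U^c(t,s)+e^{-(t-s)}U(t,s)\Pi(s)\qquad(t\ge s).
\end{equation}
Let $G_Q$ be the corresponding retarded operator, and let $K=\rho G_Z\rho q$. Unitarity and Proposition~\ref{prop:small} give $\|\rho U_Z(t,s)\rho\|\le C\jp{t-s}^{-3/2}$, so $K$ has a kernel of the kind required in Lemma~\ref{lem:volterra}. Duhamel's formula gives $(1+K)^{-1}=1-\rho G_Q\rho q$. By \eqref{eq:UQ}, this operator has norm at most $C(1+N(T))$ on $L^2(I\times\R^3)$ when $|I|=T$. By (iii), the hypothesis of Lemma~\ref{lem:volterra} holds with $p=2$ for some large $T$.

For $f\in L^2$, the function $u=\rho U_Q(\cdot,s)\rho f$ solves $(1+K)u=\rho U_Z(\cdot,s)\rho f$. The lemma and \eqref{eq:UQ} therefore give $\|\rho U^c(t,s)\rho\|\le C\jp{t-s}^{-3/2}$. Now apply Proposition~\ref{prop:transfer} with $\gamma=\frac32$.
\end{proof}

\section{Time periodic potentials}\label{sec:per}

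In this section $V$ is as in Theorem~\ref{thm:per} and $v=V^\sharp$. By scaling we may take $\omega=1$. We identify periodic functions with their sequences of Fourier coefficients, and put
\[
\Fl=L^2((\R/2\pi\Z)\times\R^3)=\ell^2(\Z;L^2),\qquad G_\la=\bigoplus_nR_0(\la+n)\quad(\Im\la\ge0).
\]
We also identify a state with its periodic factor, so that \eqref{eq:state} reads $u=-G_\la Vu$ with $v^{1/2}u\in\Fl$. We use the standard bound \cite{Ag}
\begin{equation}\label{eq:agmon}
\|\one_BR_0(\la)\one_B\|_{L^2\to L^2}\le C_B\jp{\la}^{-\frac12}\quad\text{for every ball }B.
\end{equation}

As in \cite{G1}, \emph{if $\sigma_1^2,\sigma_2^2\in\K_0$, then $\sigma_1G_\la\sigma_2$ is compact on $\Fl$ and norm continuous in $\la$.} Indeed, by \eqref{eq:schur} and Lemma~\ref{lem:approx} we may assume that $\sigma_1,\sigma_2\in L^\infty_c$. The blocks $\sigma_1R_0(\la+n)\sigma_2$ are then Hilbert--Schmidt and continuous in $\la$, and they tend to zero as $|n|\to\infty$ by \eqref{eq:agmon}.

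\begin{lemma}\label{lem:states}
Every state $u$ has $u^\sharp\in L^\infty$. If its quasi-energy $\la$ is not an integer, then $u^\sharp\le C_N\jp x^{-N}$ for every $N$.
\end{lemma}

\begin{proof}
Write $V=Z+W$ as in Lemma~\ref{lem:approx}, with $\|Z\|_Y$ small. Here $W$ is a trigonometric polynomial with coefficients in $L^\infty_c$. We denote by $|u(x)|_2$ the $\ell^2$ norm of the sequence $(u_n(x))$.

\emph{Step 1: boundedness.} By \eqref{eq:schur}, $u=-\sum_k(-G_\la Z)^kG_\la Wu$. The function $|Wu|_2$ is in $L^2$ and has compact support. So \eqref{eq:chain} gives
\begin{equation}\label{eq:u2}
|u(x)|_2\le C\int\frac{|Wu(y)|_2}{|x-y|}\,dy\le C\jp x^{-1}.
\end{equation}
The operator $G_\la V$ has norm at most $\|V\|_Y/4\pi$ on $X_p=L^\infty_x(\ell^p)$, for $p=1,2$. If $\|Z\|_Y$ is small enough, $(G_\la V)^3-(G_\la W)^3$ has norm at most $\frac14$ on both spaces.

The operator $(G_\la W)^3$ is a finite sum of terms of the following form. Each term shifts the index by a fixed amount, and produces the $n$th entry by applying
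\[
R_0(\la+n)f_1R_0(\la+n+k)f_2R_0(\la+n+k')f_3 ,
\]
where $k,k'$ are fixed and $f_1,f_2,f_3\in L_c^\infty$. The kernel of $R_0$ is locally square integrable in each variable, uniformly in the other. Applying \eqref{eq:agmon} to the middle factor, we see that the product has a kernel bounded by $C\jp n^{-1/2}|f_3(y)|$. So for large $n_0$, the part of $(G_\la W)^3$ with $|n|>n_0$ has norm at most $\frac14$ on $X_1$ and $X_2$. The part with $|n|\le n_0$ maps $X_2$ to $X_1$.

Since $u=-(G_\la V)^3u$, we conclude that $u=Bu+f$, where $f\in X_1$ and $\|B\|\le\frac12$ on both spaces. Hence $u=\sum B^kf\in X_1$, that is, $u^\sharp\in L^\infty$.

\emph{Step 2: absence of radiation.} Let $F=Vu$. Each $F_n$ is integrable by \eqref{eq:u2}. Since $V$ is real,
\[
0=-\Im\jp{u,Vu}_\Fl=\sum_n\Im\jp{R_0(\la+n)F_n,F_n}=\sum_{\la+n>0}\frac{k_n}{16\pi^2}\int_{S^2}|\widehat{F_n}(k_n\theta)|^2\,d\theta,
\]
where $k_n=\sqrt{\la+n}$. So $\widehat{F_n}$ vanishes on the sphere of radius $k_n$ whenever $\la+n>0$.

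\emph{Step 3: decay.} Let $\la\notin\Z$, so that $\inf_n|k_n|>0$. Fix $x\neq0$ and put $e=x/|x|$. Take a smooth function $\beta$ on $[-1,1]$ with $\beta=0$ on $[-1,-\frac12]$ and $\beta=1$ on $[\frac12,1]$. If $\la+n>0$ and $k=k_n$, Step 2 shows that $u_n(x)=-\int E_n(x-y)F_n(y)\,dy$, where
\[
E_n(y)=\frac{e^{ik|y|}}{4\pi|y|}-\frac{ik}{8\pi^2}\int_{S^2}\beta(\theta\cdot e)e^{ik\theta\cdot y}\,d\theta .
\]
Let $\bar\beta(s)$ be the mean of $\beta(\theta\cdot e)$ over the circle $\theta\cdot y=s|y|$. An integration by parts gives
\[
4\pi|y|E_n(y)=(1-\bar\beta(1))e^{ik|y|}+\bar\beta(-1)e^{-ik|y|}+\int_{-1}^1\bar\beta'(s)e^{ik|y|s}\,ds .
\]
The variation of $\bar\beta$ is at most $\pi\|\beta'\|_\infty$, so $|E_n(y)|\le C|y|^{-1}$. If $y$ makes an angle of at most $\pi/6$ with $e$, then $\bar\beta=1$ on $[\frac{\sqrt3}2,1]$ and $\bar\beta=0$ on $[-1,-\frac{\sqrt3}2]$, and all derivatives of $\bar\beta$ are bounded uniformly in $y$. For such $y$ we get $|E_n(y)|\le C_N|y|^{-1-N}$, uniformly in $n$. If $\la+n<0$, the kernel of $R_0(\la+n)$ itself satisfies these two bounds.

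When $|y|\le|x|/2$, the vector $x-y$ makes an angle of at most $\pi/6$ with $e$. Summing over $n$, we obtain
\[
u^\sharp(x)\le C\int_{|y|>|x|/2}\frac{v(y)u^\sharp(y)}{|x-y|}\,dy+C_N|x|^{-N}\|v\|_\K\|u^\sharp\|_\infty .
\]
Let $m(R)=R^N\sup_{|x|\ge R}u^\sharp(x)$. Since $\|v\one_{\{|y|>R/2\}}\|_\K\to0$, we have $m(R)\le\frac12m(R/2)+C$ for all large $R$. So $m$ is bounded.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:per}]
The states of quasi-energy $\la$ correspond, through $u\mapsto v^{1/2}u$, to the kernel of
\[
1+v^{1/2}G_\la v^{1/2}\,(V/v),
\]
which is a compact perturbation of the identity. So they form a finite dimensional space. For $\la=0$ and the potential $gV$, this space is trivial unless $-1/g$ is an eigenvalue of a fixed compact operator. This proves the last assertion of the theorem.

By Lemma~\ref{lem:states} and the hypothesis, every state has $u^\sharp\in L^1\cap L^\infty$. It therefore belongs to $C(\R;L^2)$ and solves \eqref{eq:S} in the sense of distributions. By uniqueness for the free equation, it is a solution in the sense of Section~\ref{sec:prop}. By unitarity, states whose quasi-energies differ modulo $1$ are orthogonal at every time.

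Only finitely many quasi-energies occur in $[0,1]$. Otherwise there are states $u^j$ with $\|v^{1/2}u^j\|_\Fl=1$ and distinct quasi-energies $\la_j\to\la$. By compactness, along a subsequence $v^{1/2}u^j\to v^{1/2}u$, where $u\ne0$ is a state of quasi-energy $\la$. Let $\sigma^2=u^\sharp\in\K_0$. Then $\sigma u^j=-\sigma G_{\la_j}Vu^j\to\sigma u$ in $\Fl$, and $u/\sigma\in\Fl$. Hence $\jp{u^j,u}_\Fl\to\|u\|_\Fl^2>0$, which contradicts orthogonality.

Let $\phi_1,\dots,\phi_J$ be states that form an orthonormal basis of the span of all states. The projection $\Pi(t)$ is then periodic. By Lemma~\ref{lem:approx}, $V$ is admissible, and we may enlarge $w$ so that $\phi_j^\sharp\le w$ for all $j$. Put
\[
\sigma^2=v+w,\qquad\tilde q=\sigma^{-1}(V-i\Pi)\sigma^{-1},\qquad T_\la=\sigma G_\la\sigma .
\]
Then $\tilde q$ is bounded on $\Fl$ and $T_\la$ is compact.

We claim that $1+T_\la\tilde q$ is invertible for real $\la$. Suppose that $f=-T_\la\tilde qf$, and let $u=f/\sigma$. Since $\Im T_\la\ge0$,
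\[
-\|\Pi u\|_\Fl^2=\Im\jp{\tilde qf,f}=\Im\jp{T_\la\tilde qf,\tilde qf}\ge0 .
\]
So $\Pi u=0$, and therefore $u=-G_\la Vu$. Thus $u$ is a state, and $u=\Pi u=0$. The claim follows from the Fredholm alternative. By continuity, $(1+T_\la\tilde q)^{-1}$ is uniformly bounded for $0\le\Re\la\le1$ and $0\le\Im\la\le\eps_0$, with some $\eps_0>0$.

The Fourier transform in $t$, grouped according to the cosets $\la+\Z$, identifies $L^2_{t,x}$ with $L^2([0,1];\Fl)$. Under this identification $\tilde q$ acts in each fibre, and $T^\eps=e^{-\eps t}\sigma G\sigma e^{\eps t}$ acts as $T_{\la+i\eps}$. So $1+T^\eps\tilde q$ is invertible on $L^2_{t,x}$, uniformly for $0<\eps\le\eps_0$.

Let $f\in L^2_{t,x}$ have compact support in $t$, and let $\psi=G_Q\rho f$, with $G_Q$ as in Section~\ref{sec:together}. By \eqref{eq:UQ} and \eqref{eq:loc}, $e^{-\eps t}\sigma\psi\in L^2_{t,x}$. Duhamel's formula reads
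\[
(1+T^\eps\tilde q)\,e^{-\eps t}\sigma\psi=T^\eps e^{-\eps t}(\rho/\sigma)f .
\]
Letting $\eps\to0$, we obtain $\|\rho G_Q\rho f\|_{L^2_{t,x}}\le C\|f\|_{L^2_{t,x}}$. By \eqref{eq:UQ}, $N(T)$ is bounded. Theorem~\ref{thm:main} now gives the dispersive estimate for $U^c$.

It remains to identify the projection. For $f\in L^1\cap L^2$, the sequence $\jp{U^c(s+2\pi k,s)f,f}$, $k\in\Z$, is summable. So the spectral measure of $(1-\Pi(s))f$ for the monodromy operator is absolutely continuous. The range of $\Pi(s)$ is spanned by eigenvectors. Hence $P_{ac}(s)=1-\Pi(s)$.
\end{proof}

\section{Potentials with arbitrary time dependence}\label{sec:appl}

We prove Corollary~\ref{cor:appl}. Throughout, $J=0$.

\begin{proof}[Proof of (a)]
Let $\sigma^2=\sup_t|V|$. If $\|\sigma^2\|_\K<4\pi$, then \eqref{eq:schur} and the Neumann series show that $\sigma G_V\rho$ is bounded on $L^2_{t,x}$. Hence so is $\rho G_V\rho=\rho G\rho-\rho GVG_V\rho$, and condition (iii) of Theorem~\ref{thm:main} holds.

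Now suppose that $\sup_t\|V(t)\|_{3/2}<c_0$. The endpoint Strichartz estimate \cite{KT} and a Neumann series give an $L^2_tL^6_x$ bound for the bounded potentials $V\one_{\{Z^\sharp\le n\}}$, uniformly in $n$; see \cite[Section 5]{RS}. Letting $n\to\infty$ gives condition (ii).
\end{proof}

\begin{proof}[Proof of (b)]
We take $Z=0$ and $w=Ce^{-|x|}$. The hypotheses imply that $V\ge0$. We have
\[
\rho G_V\rho=\rho G\rho-\rho G_V(VG\rho).
\]
By the inhomogeneous local smoothing estimate \cite{KPV}, $VG\rho$ is bounded from $L^2_{t,x}$ to $L^2_tH^1_x$. To verify (iii), it therefore suffices to bound $\rho G_VF$ in $L^2_{t,x}$ by $\|F\|_{L^2_tH^1_x}$, for $F\in C_0^\infty$ supported in $|x|\le R+1$.

The function $u=G_VF$ is a Schwartz function of $x$. On a time interval that starts before the support of $F$, set
\[
X=\iint\jp x^{-7}(|u|^2+|\nabla u|^2)\,dx\,dt,\qquad X_1=X^{1/2}\|F\|_{L^2_tH^1_x}.
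\]
Differentiating the mass and the energy $\int(|\nabla u|^2+V|u|^2)\,dx$ gives
\[
\sup_t\|u\|_2^2\lesssim X_1,\qquad\sup_t\|\nabla u\|_2^2\lesssim X+X_1 .
\]
With $a=\jp x$, the Morawetz identity reads
\[
\frac d{dt}\,2\Im\int\bar u\,\nabla a\cdot\nabla u=\int\Big(4\nabla^2a(\nabla u,\nabla\bar u)-\Delta^2a\,|u|^2-2\nabla a\cdot\nabla V\,|u|^2\Big)+\mathcal E,
\]
where the terms $\mathcal E$ involving $F$ have time integral $O(X_1)$. We have $\nabla^2a\ge\jp x^{-3}$, $-\Delta^2a=15\jp x^{-7}$ and $\nabla a\cdot\nabla V\le0$. Hence
\[
X\lesssim\sup_t\|u\|_2\|\nabla u\|_2+X_1\lesssim X_1^{1/2}(X+X_1)^{1/2}+X_1 .
\]
It follows that $X\lesssim X_1$, that is, $X\lesssim\|F\|^2_{L^2_tH^1_x}$, uniformly in the time interval.
\end{proof}

\begin{proof}[Proof of (c) and of its converse]
Let $q=V/w$. For $t>0$ let $k(t)=i\rho e^{-itH_0}\rho$, and let $k(t)=0$ otherwise. For $t>0$ these operators are compact and norm continuous in $t$, and $\|k(t)\|\lesssim\jp t^{-3/2}$. Hence:
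\begin{quote}
$(*)$ if $f_n\to f$ weak-$*$ in $L^\infty(\R;L^2)$, then $k*f_n(t)\to k*f(t)$ in $L^2$ for every $t$, and the convergence is bounded.
\end{quote}
Let $Kf=k*(qf)$. With $h=\rho u$ and $q'=V'/w$, equation \eqref{eq:trapped} says that $h=-k*(q'h)$ in $L^\infty(\R;L^2)$.

Assume the condition in (c). We claim that
\begin{equation}\label{eq:lower}
\|f\|\le C\|(1+K)f\|\quad\text{in }L^\infty(\R;L^2).
\end{equation}
If not, there are $f_n$ of norm $1$ such that $h_n=-Kf_n$ satisfies $\|h_n-f_n\|\to0$. After a translation in time, which replaces $q$ by a translate $q_n$, we may assume that $\|h_n(0)\|_2\ge\frac12$. Pass to a subsequence along which $q_n\to q'$ and $q_nf_n$ both converge weak-$*$. By $(*)$, $h_n(t)\to h(t)$ in $L^2$ for every $t$, where $h$ is continuous and $h(0)\ne0$. The weak-$*$ limit of $q_nf_n$ is then $q'h$. So $h=-k*(q'h)$, a contradiction.

Let $f$ be bounded and supported in a finite time interval. By unitarity, the causal solution $f-\rho G_V\rho qf$ of $(1+K)u=f$ is bounded on $\R$, so \eqref{eq:lower} applies to it. Thus $(1+K)^{-1}$ is bounded on $L^\infty(I;L^2)$, uniformly in $I$. Lemma~\ref{lem:volterra} with $p=\infty$ gives $\|\rho U(t,s)\rho\|\le C\jp{t-s}^{-3/2}$, and Proposition~\ref{prop:transfer} gives \eqref{eq:disp}.

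Conversely, assume \eqref{eq:disp}. Let $q_n\to q'$ weak-$*$, where the $q_n$ are translates of $q$, and let $K_n$ be the corresponding operators. On $L^\infty(\R;L^2)$ we have $(1+K_n)^{-1}=1-K_n'$, where the kernels of the $K_n'$ are $O(\jp{t-s}^{-3/2})$ uniformly in $n$. Suppose that $h$ is bounded and $h=-k*(q'h)$. By $(*)$, $(1+K_n)h(t)\to0$ boundedly for every $t$. Since $h=(1-K_n')(1+K_n)h$, dominated convergence gives $h=0$.
\end{proof}

\end{document}
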